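\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Maximizing metrics for the first Steklov eigenvalue]
{Maximizing metrics for the first Steklov eigenvalue on surfaces of arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact surface with boundary, orientable or not, carries a smooth
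metric which maximizes $\sigma_1L$, the product of the first nonzero Steklov eigenvalue
and the boundary length. Such a metric comes from a branched free boundary minimal surface
in a euclidean ball. The main step is to show that the supremum of $\sigma_1L$ increases
strictly whenever a strip is attached to the boundary. For a strip joining different
boundary components we obtain this by proving a conjecture of Petrides: there are two
points, on different components, which are separated by every free boundary minimal
immersion by first eigenfunctions. The separation theorem holds for every metric and
every positive eigenvalue.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected surface with nonempty boundary. For a metric $g$ on $M$ we
write $0=\sigma_0<\sigma_1(g)\leq\sigma_2(g)\leq\cdots$ for the Steklov eigenvalues and
$L(g)$ for the length of $\p M$, and we let $\sigma^*(M)$ be the supremum of $\sigma_1L$
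over all smooth metrics. When $M$ is orientable of genus $\gamma$ with $k$ boundary
components we also write $\sigma^*(\gamma,k)$. A. Fraser and R. Schoen \cite{FS} showed
that a metric which attains the supremum comes from a minimal surface in a ball meeting the
boundary sphere orthogonally. The main theorem of their paper asserts that such a metric
exists when $M$ is orientable of genus $0$ or is a M\"obius band. Our purpose is to remove
the restriction on the topology.

\begin{theorem}\label{main}
Every compact connected surface $M$ with nonempty boundary, orientable or not, has a smooth
metric $g$ with $\sigma_1(g)L(g)=\sigma^*(M)$. For some $n$ there is a branched conformal
free boundary minimal immersion of $(M,g)$ into the unit ball $B^n$ by first
eigenfunctions, and on $\p M$ the induced metric is a constant multiple of $g$.
\end{theorem}

The difficulty is that the conformal structures of a maximizing sequence might degenerate.
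R. Petrides \cite{P1} showed in the orientable case that a maximizer exists provided that
\begin{equation}\label{gaps}
 \sigma^*(\gamma,k)>\sigma^*(\gamma,k-1)\quad\mbox{and}\quad
 \sigma^*(\gamma,k)>\sigma^*(\gamma-1,k+1),
\end{equation}
where the first condition is omitted if $k=1$ and the second if $\gamma=0$. The argument
for the first inequality in \cite{FS} has a gap (see the appendix of \cite{GL}), and so
does the argument for the general case in \cite{MP} (see the introduction of \cite{KKMS}).
M. Karpukhin, R. Kusner, P. McGrath and D. Stern \cite{KKMS} gave a new approach to the
first inequality and proved the second for $\gamma=1$. This gives existence for orientable
surfaces of genus $0$ and $1$. For fixed $\gamma$ and sufficiently large $k$ the second
inequality can also be deduced by comparison with closed surfaces (see \cite{GL},
\cite{KS}, \cite{P2}). The general case was left open in \cite{KKMS}, \cite{P2} and
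\cite{KPS}.

Both inequalities compare a surface with one obtained from it by attaching a strip to the
boundary. We prove strict monotonicity for every such attachment.

\begin{theorem}\label{monotone}
Let $M'$ be obtained by attaching a strip to the boundary of a compact connected surface
$M$. For every smooth metric $g$ on $M$ and every $j\geq1$ there is a smooth metric $g'$ on
$M'$ with $\sigma_j(g')L(g')>\sigma_j(g)L(g)$.
\end{theorem}

Together with Theorem \ref{main} this shows that $\sigma^*(M')>\sigma^*(M)$. In
particular, for all $\gamma\geq0$ and $k\geq1$,
\[ \sigma^*(\gamma,k)<\sigma^*(\gamma,k+1)<\sigma^*(\gamma+1,k). \]

By an {\it eigenmap} for a Steklov eigenvalue $\sigma>0$ we mean a weakly conformal map
$\vp:M\to\R^n$, with $n$ arbitrary, whose components lie in the $\sigma$-eigenspace and
which has $|\vp|=1$ on $\p M$. It was discovered in \cite{KKMS} that if a strip attached at
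points $p$ and $q$ fails to increase the first eigenvalue, then some sphere valued map of
the boundary by first eigenfunctions identifies $p$ with $q$. Petrides \cite{P2} added the
requirement of conformality, and reduced the existence problem to a conjecture
\cite[Conjecture 0.1]{P2}. That conjecture is the case of the following theorem in which
$g$ is maximizing and $\sigma=\sigma_1$.

\begin{theorem}\label{separate}
Let $(M,g)$ be a compact connected surface with at least two boundary components, and let
$\sigma>0$ be a Steklov eigenvalue. There are points $p$ and $q$ on different components of
$\p M$ such that $\vp(p)\neq\vp(q)$ for every eigenmap $\vp$ for $\sigma$.
\end{theorem}

This theorem is the main new ingredient. In Section \ref{section:strip} we give a direct
proof of the reduction to it, which applies to all eigenvalues and to non-orientable
surfaces. In Section \ref{section:reflection} we continue the boundary curves of an
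eigenmap into the complex domain by means of a Riccati equation. If the continuations of
all the boundary curves agree, the monotonicity formula shows that the image is planar.
Otherwise we reflect back and forth between two boundary curves and obtain a periodic chain
of curves. Different eigenmaps correspond to different quadrics containing the boundary,
and in Section \ref{section:quadrics} we associate to each quadric an operator on a two
dimensional vector space over a field of Laurent series. There are then two cases. In the
first, the eigenmaps have a component in common, up to scale and rotation. In the second,
the operators are also Volterra operators, and a theorem of Schur forces them to commute.
In Section \ref{section:existence} we show that neither case allows every pair of points to
be identified, and we deduce the three theorems. For the passage from Theorem
\ref{monotone} to Theorem \ref{main} we use results of Petrides \cite{P1} and V. Medvedev
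\cite{Me}, which are stated in Section \ref{section:prelim}.

The corresponding existence problem for the Laplacian on closed surfaces was solved by
Petrides \cite{P2} in the orientable case and by Karpukhin, Petrides and Stern \cite{KPS}
in general. There the two ends of a handle can be brought together, and the final
contradiction is local. As is pointed out in \cite{KPS}, this is not possible for a strip
joining different boundary components. We note that our method does not identify the
maximizers or exclude interior branch points. Nor does Theorem \ref{monotone} give
maximizers for $j\geq2$, where a maximizing sequence may split into several surfaces.

\section{Notation and preliminaries}\label{section:prelim}

All surfaces are compact and connected and have nonempty boundary unless we say otherwise.
We write $E(u)$ for the Dirichlet integral, $ds$ for arclength on $\p M$, and $\eta$ for
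the outward unit conormal. A Steklov eigenfunction is a harmonic function with
$u_\eta=\sigma u$ on $\p M$. The eigenvalues are the min-max values of
$E(u)/\int_{\p M}u^2\,ds$ on $H^1(M)$, so they depend only on the conformal class and the
boundary measure. Within a conformal class any smooth positive boundary measure can be
prescribed. An eigenmap is a branched minimal immersion into $B^n$ satisfying the free
boundary condition, and by conformality
\begin{equation}\label{speed}
 |\vp_s|=|\vp_\eta|=\sigma\quad\mbox{on }\p M.
\end{equation}
The dot product on $\C^m$ is always the complex {\it bilinear} one.

To attach a strip at distinct points $p,q\in\p M$ is to glue two opposite sides of a
rectangle to small intervals about $p$ and $q$. There are two ways of doing so, which
differ by a half twist. By the classification of surfaces, the resulting pair of surfaces
depends up to diffeomorphism only on whether $p$ and $q$ lie on the same boundary
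component. We write $M_0\prec M$ if $M$ is diffeomorphic to a surface obtained from $M_0$
by attaching one or more strips in succession. The disk precedes every other surface.

For a conformal class $c$ let $\sigma^*(M,c)$ be the supremum of $\sigma_1L$ over $c$. We
will use the following known results, none of which requires orientability.

\begin{theorem}\label{known}
{\rm(a)} If $\sigma^*(M,c)>2\pi$, then $\sigma^*(M,c)$ is attained by a smooth metric in
$c$.

{\rm(b)} The function $c\mapsto\sigma^*(M,c)$ is continuous under smooth convergence of
conformal classes.

{\rm(c)} Suppose that a sequence $c_i$ has no subsequence which converges modulo
diffeomorphisms. Pass to a subsequence along which a fixed nonempty family of disjoint
geodesic arcs and closed geodesics of the constant curvature representatives collapses, and
let $M_1,\ldots,M_r$ be the components with nonempty boundary of the compactified limit.
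Then
\[ \limsup_{i\to\infty}\sigma^*(M,c_i)\leq\max\{2\pi,\sigma^*(M_1),\ldots,\sigma^*(M_r)\}. \]
For the annulus and the M\"obius band the limit is $2\pi$.
\end{theorem}

Part (a) is due to Petrides \cite{P1}; see also \cite[Theorem 1.3]{Me}. The boundary
density of the maximizer is $|u_\eta|$ for a smooth free boundary harmonic map $u$ into a
ball, and this is positive by the Hopf lemma, so the metric may be taken to be smooth. Part
(b) is proved in \cite[Section 2]{Me}, and (c) is contained in the first eigenvalue case of
\cite[Theorem 1.4]{Me} and the remarks which follow it.

\begin{lemma}\label{topology}
In Theorem \ref{known}{\rm(c)} we have $M_i\prec M$ for each $i$.
\end{lemma}

\begin{proof}
We collapse the curves one at a time. At each step we pass from a surface $N$ to a
component $N_0$, with nonempty boundary, of the surface obtained by cutting along an arc,
or by cutting along a closed curve and filling in with disks. (A collapsing boundary
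component is simply filled in.) If we cut along a nonseparating arc, then $N$ is $N_0$ with
a strip attached. If the arc separates, then $N$ is a boundary connected sum of $N_0$ with
a surface $N_1$. For a closed curve $N$ is an interior connected sum of $N_0$ with a
possibly closed surface. Since $N_0$ has boundary, this is again a boundary connected sum
with a surface $N_1$. Now $N_1$ is a disk with strips attached, so either $N_0\prec N$, or
$N_1$ is a disk and $N_0$ is diffeomorphic to $N$. The latter does not happen at the first
step, because a geodesic does not cut off a disk.
\end{proof}

We will also need two facts about Volterra operators. Let $\mathcal V$ be the algebra of
complex valued real analytic functions $U(y,s)$ on $\R^2$ with the product
\[ (UW)(y,s)=\int_s^yU(y,t)W(t,s)\,dt. \]
For each $y_0\in\R$ this algebra acts on real analytic functions on $\R$ by
$(U_{y_0}f)(y)=\int_{y_0}^yU(y,s)f(s)\,ds$. Part (b) of the next lemma is a version of a
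theorem of I. Schur \cite{S}.

\begin{lemma}\label{volterra}
{\rm(a)} If $U\in\mathcal V$ and $\kappa\in\C$ are not both zero, then $U_{y_0}-\kappa$ is
injective for some $y_0$.

{\rm(b)} The algebra $\mathcal V$ has no zero divisors, and the centralizer of a nonzero
element is commutative.
\end{lemma}

\begin{proof}
Put $r_d=(y-s)^{d-1}/(d-1)!$. A nonzero $U$ has an expansion
$U=a(y)r_d+a_1(y)r_{d+1}+\cdots$ along the diagonal with $a\not\equiv0$. We call
$d=\ord U\geq1$ its order and $a$ its leading coefficient. If $f$ vanishes to order exactly
$n$ at $y_0$, then $U_{y_0}f$ vanishes to order at least $n+d$, with equality if
$a(y_0)\neq0$. This proves (a).

If $W=b\,r_e+b_1r_{e+1}+\cdots$, then
\[ UW=ab\,r_{d+e}+(ab_1+a_1b-d\,ab')\,r_{d+e+1}+\cdots. \]
Thus orders add and leading coefficients multiply. Moreover $[U,W]$ is zero or has order
greater than $d+e$, and if it is zero then $a'/(da)=b'/(eb)$. It follows that for any
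nonzero $U,W$ in the centralizer $\mathcal Z$ of a nonzero element we have $a^e=c\,b^d$
with $c$ constant.

Suppose $\mathcal Z$ is not commutative, and choose noncommuting $U,W\in\mathcal Z$ for
which $\delta=\ord[U,W]-d-e$ is least. The element $R=U^e-cW^d$ of $\mathcal Z$ is zero or
has order greater than $de$. On the other hand
\[ [R,W]=[U^e,W]=\sum_{i=0}^{e-1}U^i[U,W]U^{e-1-i}, \]
and the terms of this sum have the same order $de+e+\delta$ and the same leading
coefficient. Therefore $R$ and $W$ do not commute, and they contradict the minimality of
$\delta$.
\end{proof}

\section{The effect of attaching a strip}\label{section:strip}

In this section we show that a strip raises the eigenvalue unless some eigenmap identifies
its ends. Statements of this kind are due to \cite{KKMS} and \cite{P2}. The first step
below is the Hahn--Banach argument of N. Nadirashvili \cite{N} and \cite{FS}, and the
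extension estimate in the third step is of the type used in \cite[Lemma 8.11]{KKMS}.

\begin{proposition}\label{strip}
Let $j\geq1$, and let $p,q$ be distinct points of $\p M$. Assume that no eigenmap $\vp$ for
$\sigma_j(g)$ has $\vp(p)=\vp(q)$. Then each of the two surfaces $M'$ obtained by attaching
a strip at $p$ and $q$ has a smooth metric $g'$ with $\sigma_j(g')L(g')>\sigma_j(g)L(g)$.
\end{proposition}

\begin{proof}
We scale $g$ so that $\sigma_j=1$. Let $V$ be the corresponding eigenspace, and put
$\|v\|^2=E(v)+\int_{\p M}v^2\,ds$.

\medskip\noindent
{\em Step 1.} We choose a variation of the metric.

Let $h$ be a smooth symmetric $(0,2)$-tensor supported in the interior of $M$, and let
$\psi$ be a smooth function on $\p M$ of mean zero which vanishes near $p$ and $q$. Set
\[ D(u)=-\int_M\langle\tau(u),h\rangle\,da-\int_{\p M}\psi u^2\,ds,\qquad
   \tau(u)=du\otimes du-\tfrac12|\nabla u|^2g. \]
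As $h$ and $\psi$ vary we obtain a linear space of quadratic forms on
$V_0=\{u\in V:u(p)=u(q)\}$. Suppose $V_0\neq0$ and this space misses the open cone of
positive definite forms. Separating the two convex sets, we find $u_1,\ldots,u_n\in V_0$,
not all zero, with $\sum D(u_i)=0$ for all $h$ and $\psi$. Then $\sum\tau(u_i)=0$, and
$\sum u_i^2$ is a positive constant on $\p M$. A multiple of $(u_1,\ldots,u_n)$ is thus an
eigenmap which identifies $p$ and $q$, contrary to assumption. We may therefore fix $h$ and
$\psi$ with $D$ positive definite on $V_0$. Since $V$ is finite dimensional, there are then
$\Lambda,c>0$ with
\begin{equation}\label{positive}
 D(u)+\Lambda(u(p)-u(q))^2\geq c\|u\|^2\quad\mbox{for }u\in V.
\end{equation}

\medskip\noindent
{\em Step 2.} We prove an eigenvalue inequality on $M$.

Choose conformal coordinates $z$ and $w$ on disjoint half disks centered at $p$ and $q$
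which miss the supports of $h$ and $\psi$. For small $r>0$ put $t=\sqrt r$ and
$\ell=\log(1/r)$. Let $\delta(v)$ be the mean of $v$ on the half circle $|z|=r$ minus its
mean on $|w|=r$. Integration in the radial direction gives $\delta(v)^2\leq C\ell\|v\|^2$
on $H^1(M)$, while $\delta(u)=u(p)-u(q)+O(r)\|u\|$ on $V$. Here and below the constants do
not depend on $r$. Let $E_t$ be the Dirichlet integral of $g+th$, and let
$d\mu=(1+t\psi)\,ds$. Then
\[ E_t(v)-\int_{\p M}v^2\,d\mu=E(v)-\int_{\p M}v^2\,ds+tD(v)+O(t^2)\|v\|^2. \]

Let $H\subset H^1(M)$ consist of the functions which are orthogonal on $\p M$ to the
eigenfunctions with eigenvalue less than $1$. It has codimension at most $j$. For $v\in H$
write $v=u+v_1$ with $u\in V$ and $v_1$ orthogonal to $V$. After decreasing $c$ we have
\[ E(v)-\int_{\p M}v^2\,ds=E(v_1)-\int_{\p M}v_1^2\,ds\geq c\|v_1\|^2. \]
For small $r$ we have $\pi/\ell\geq2\Lambda t$, and also
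$2\delta(v)^2\geq\delta(u)^2-2\delta(v_1)^2$. Hence by \eqref{positive}
\begin{multline*}
 E_t(v)+\frac\pi\ell\,\delta(v)^2-\int_{\p M}v^2\,d\mu\\
 \geq c\|v_1\|^2+t\big(c\|u\|^2-C\|u\|\,\|v_1\|-C\ell\|v_1\|^2\big)-Ct^2\|v\|^2.
\end{multline*}
Since $t\ell\to0$, there is $c_1>0$ such that for small $r$
\begin{equation}\label{onM}
 E_t(v)+\frac\pi\ell\,\delta(v)^2\geq(1+c_1t)\int_{\p M}v^2\,d\mu\quad\mbox{for }v\in H.
\end{equation}

\medskip\noindent
{\em Step 3.} We attach the strip.

Remove the half disks $|z|<r$ and $|w|<r$, and glue in the rectangle
$R=[0,\ell]\times[0,\pi]$ using the angular coordinates. Replacing $w$ by $-\bar w$ gives
the other way of attaching it. In the coordinates $\log z$ and $\log w$ we see that $g+th$
and the flat metric on $R$ define a smooth conformal structure on $M'$. Given
$u\in H^1(M')$, let $\hat u\in H^1(M)$ agree with $u$ outside the two half disks and be
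harmonic inside them, with the Neumann condition on their diameters. Write
$u=\sum_{n\geq0}u_n(x)\cos n\theta$ on $R$. The energy of $\hat u$ in the half disks is
$\frac\pi2\sum n(u_n(0)^2+u_n(\ell)^2)$. Minimizing the energy of each mode with its end
values fixed, we get
\[ \int_R|\nabla u|^2\geq\frac\pi\ell\big(u_0(0)-u_0(\ell)\big)^2
   +\frac\pi2\sum_{n\geq1}n\tanh\frac{n\ell}2\,\big(u_n(0)^2+u_n(\ell)^2\big). \]
Since $\tanh(\ell/2)\geq1-2r$, this gives
$E(u)\geq(1-2r)\big(E_t(\hat u)+\frac\pi\ell\delta(\hat u)^2\big)$.

Let $\mu'$ be the restriction of $\mu$ to $\p M\cap\p M'$; its mass is $L(g)-O(r)$. The
condition $\hat u\in H$ defines a subspace of $H^1(M')$ of codimension at most $j$, and by
\eqref{onM} we have on this subspace
\[ E(u)\geq(1-2r)(1+c_1t)\int u^2\,d\mu'. \]
Because $r=t^2$, we may fix $r$ so small that $(1-2r)(1+c_1t)\,\mu'(\p M')>L(g)$. Finally
we extend $\mu'$ to a smooth positive measure on $\p M'$ whose density on the two free
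sides of $R$ has small $L^2$ norm. By the trace embedding of $H^1(M')$ in $L^4(\p M')$,
this adds to $\int u^2\,d\mu'$ at most an arbitrarily small multiple of
$E(u)+\int u^2\,d\mu'$. The min-max principle now shows that a conformal metric $g'$ with
this boundary measure has $\sigma_j(g')L(g')>L(g)$.
\end{proof}

\section{Continuation and reflection of the boundary curves}\label{section:reflection}

In this section and the next we fix $(M,g)$ and an eigenvalue $\sigma>0$ which has an
eigenmap, and we scale $g$ so that $\sigma=1$. If $\vp$ and $\tilde\vp$ are eigenmaps, then
so is $(\vp,\tilde\vp)/\sqrt2$. We may therefore fix an eigenmap $\Phi:M\to\R^m$ with
linearly independent components such that every eigenmap has the form $S\Phi$ for a matrix
$S$.

\begin{definition}
Let $\mL$ be the space of complex symmetric $m\times m$ matrices $A$ such that
$A\Phi\cdot\Phi$ is equal to a constant $\kappa=\kappa(A)$ on $\p M$. Let $\mP$ be the set
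of real positive semidefinite $A\in\mL$ with $\kappa(A)=1$.
\end{definition}

The identity matrix $I$ lies in $\mP$, and $S^tS\in\mP$ whenever $S\Phi$ is an eigenmap.

We orient the universal cover $\tilde M$, and we call its boundary components {\it lines}.
The $\C^m$ valued form $\alpha=2\p\Phi$ is holomorphic on $\tilde M$ and smooth up to the
boundary. If $s$ is positively oriented arclength on a line $\Gamma$, the Steklov condition
says that $\alpha=(\Phi_s+i\Phi)\,ds$ along $\Gamma$. Consider the linear system
\begin{equation}\label{system}
 dY=f\alpha,\qquad df=Y\cdot\alpha
\end{equation}
for holomorphic functions $Y:\tilde M\to\C^m$ and $f:\tilde M\to\C$. Since $|\Phi|=1$ on
the boundary, the pair $e^{is}(\Phi,1)$ satisfies \eqref{system} along $\Gamma$. It is
therefore the restriction of a solution $(Y_\Gamma,f_\Gamma)$ on $\tilde M$. The quotient
$\xi_\Gamma=Y_\Gamma/f_\Gamma$ is a meromorphic continuation of $\Phi|_\Gamma$, and
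\begin{equation}\label{riccati}
 \xi_\Gamma\cdot\xi_\Gamma=1,\qquad
 \alpha=d\xi_\Gamma+\xi_\Gamma\frac{df_\Gamma}{f_\Gamma},\qquad
 \frac{df_\Gamma}{f_\Gamma}=\xi_\Gamma\cdot\alpha.
\end{equation}
On $\Gamma$ the map $\xi_\Gamma$ is real and $|f_\Gamma|=1$, so by Schwarz reflection both
extend holomorphically across $\Gamma$. (The analytic continuation of a minimal surface
across a free boundary goes back to H. Lewy \cite{L}.)

We first treat the case in which all of these continuations agree.

\begin{proposition}\label{planar}
If $\xi_\Gamma$ is the same for all lines $\Gamma$, then $m=2$ and $\mP=\{I\}$.
\end{proposition}

\begin{proof}
Let $\hat M$ be $M$ if it is orientable and the oriented double cover otherwise. The common
map $\xi=Y/f$ is invariant under the deck transformations of $\tilde M\to\hat M$, and these
multiply $(Y,f)$ by constants. Away from the zeros of $f$ define $\Psi=2\re\xi-\Phi$. This
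map is harmonic. It is also conformal, since $2\p\Psi=\alpha-2(\xi\cdot\alpha)\xi$ and
$\alpha\cdot\alpha=0$. From $\xi\cdot\xi=1$ we compute
\[ \rho:=|f|^2|\Psi|^2=2|Y-f\Phi|^2+(2-|\Phi|^2)|f|^2. \]
We have $|\Phi|\leq1$, and a nonzero solution of \eqref{system} vanishes nowhere. Hence
$\rho$ is smooth and positive on all of $\tilde M$, and $d\log\rho$ is defined on $\hat M$.
Where $f\neq0$ and $\Psi$ is an immersion we have the identity underlying the monotonicity
formula,
\[ \Delta\log\rho=2\Delta\log|\Psi|=2\,\frac{|\nabla\Psi|^2\,|\Psi^\perp|^2}{|\Psi|^4}\geq0, \]
where $\Psi^\perp$ is the normal component of the position vector.

On the whole boundary $\xi=\Phi$ is real, so $\p_\eta\re\xi=0$ there. Thus $\Psi=\Phi$ and
$\Psi_\eta=-\Phi$, and so $\p_\eta\log|\Psi|=-1$. Also $df/f=i\,ds$ along the boundary, so
$\p_\eta\log|f|=1$. Therefore $\p_\eta\log\rho=0$, and integration over $\hat M$ shows that
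$\Psi^\perp=0$. A minimal surface which is tangent to its position vector is locally a cone
over a great circle. By analyticity $\Psi$ takes its values in a plane through the origin.
The same is then true of $\Phi$ on $\p M$, hence on $M$. By \eqref{speed} it follows that
$m=2$ and that $\Phi(\p M)$ contains an arc of the unit circle. The only symmetric matrix
with $Ax\cdot x=1$ on such an arc is $I$.
\end{proof}

For the rest of this section and throughout the next we fix lines $\Gamma_0$ and $\Gamma_1$
with $\xi_{\Gamma_0}\neq\xi_{\Gamma_1}$, and we abbreviate the subscripts to $0$ and $1$.

\begin{lemma}\label{nondeg}
The function $f_0/f_1$ is not constant, and no nonzero $v\in\C^m$ has $v\cdot\alpha=0$.
\end{lemma}

\begin{proof}
If $f_0/f_1$ is constant, we may multiply $(Y_1,f_1)$ by a constant so that $f_1=f_0$. By
\eqref{system}, $v=Y_1-Y_0$ is then constant and $v\cdot\alpha=0$. This means that
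$\bar v\cdot\Phi$ is holomorphic. It agrees with $\bar v\cdot\xi_0$ on $\Gamma_0$ and with
$\bar v\cdot\xi_1$ on $\Gamma_1$, so it agrees with both everywhere. Hence
$\bar v\cdot v=0$ and $\xi_0=\xi_1$, a contradiction.

If $v\neq0$ and $v\cdot\alpha=0$, then $u=\bar v\cdot\Phi$ is a nonzero holomorphic
function with $u_s=iu_\eta=iu$ on the boundary. It is thus a multiple of both $f_0$ and
$f_1$, which we have just excluded.
\end{proof}

We join $\Gamma_0$ to $\Gamma_1$ by a band in $\tilde M$ and map the band conformally to a
rectangle. Discarding the vertical sides, we obtain a conformal coordinate $z=x+iy$ on a
rectangle $J\times[0,1]$ whose bottom side lies in $\Gamma_0$ and whose top side lies in
$\Gamma_1$. From now on a prime denotes $\p/\p y$. Put
\[ \alpha_1=\alpha(\p_y)=\Phi_y+i\Phi_x,\qquad\theta_0=f_0'/f_0,\qquad\theta_1=-f_1'/f_1. \]
Then $\alpha_1=\xi_0'+\theta_0\xi_0=\xi_1'-\theta_1\xi_1$ by \eqref{riccati}. The functions
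$\xi_0,\theta_0$ are real on the bottom side, and $\xi_1,\theta_1$ are real on the top
side. We take $J$ to be a compact interval for which all four are holomorphic near the
rectangle.

Reflecting alternately in the two sides produces a chain of first order equations, similar
to the dressing chains of \cite{VS}.

\begin{lemma}\label{chain}
There is $x_0\in J$ such that the restrictions of $\xi_0,\xi_1,\theta_0,\theta_1,\alpha_1$
to the segment $x=x_0$ extend to real analytic functions of $y\in\R$, and belong to
sequences $\xi_k,\theta_k,\alpha_k$ {\rm(}$k\in\Z${\rm)} of such functions satisfying
\begin{equation}\label{dress}
 \alpha_k=\xi_k'-\theta_k\xi_k,\qquad\alpha_{k+1}=\xi_k'+\theta_k\xi_k,
\end{equation}
and, for every integer $n$,
\begin{equation}\label{symm}
 \xi_{2n-k}(2n-y)=\overline{\xi_k(y)},\qquad\theta_{2n-k}(2n-y)=\overline{\theta_k(y)}.
\end{equation}
\end{lemma}

\begin{proof}
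We construct compact intervals $J=J_0\supset J_1\supset\cdots$, and functions
$\xi_k,\theta_k$ for $-n\leq k\leq n+1$ which are holomorphic near $J_n\times[0,1]$. We
require that $\xi_k\cdot\xi_k=1$, that
\begin{equation}\label{link}
 \xi_k'+\theta_k\xi_k=\xi_{k+1}'-\theta_{k+1}\xi_{k+1},
\end{equation}
and that $\xi_{-k}(z)=\overline{\xi_k(\bar z)}$ near the bottom side and
$\xi_{2-k}(z)=\overline{\xi_k(\bar z+2i)}$ near the top side, with the same relations for
$\theta_k$. Each condition is imposed whenever all of its indices are in range. The case
$n=0$ has been done.

Given the $n$-th stage, define $\xi_{-n-1}$ and $\theta_{-n-1}$ near the bottom side by
reflecting $\xi_{n+1}$ and $\theta_{n+1}$. The reflection of \eqref{link} for $k=n$ is
\eqref{link} for $k=-n-1$. Let $\beta=\xi_{-n}'-\theta_{-n}\xi_{-n}$, take a nonzero
holomorphic solution of $f'=\theta_{-n-1}f$, and put $Y=f\xi_{-n-1}$. Then $Y'=f\beta$ and
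$f'=Y\cdot\beta$. This linear system has holomorphic coefficients near the whole rectangle,
so $\xi_{-n-1}=Y/f$ and $\theta_{-n-1}=f'/f$ extend meromorphically to it. In the same way
we obtain $\xi_{n+2}$ and $\theta_{n+2}$ by reflecting $\xi_{-n}$ and $\theta_{-n}$ in the
top side, now taking $f'=-\theta_{n+2}f$. We choose $J_{n+1}$ so as to avoid the finitely
many poles.

Let $x_0$ lie in every $J_n$. On the segment $x=x_0$ we have analytic functions which
satisfy \eqref{link} for all $k$, and which satisfy \eqref{symm} near $y=0$ for $n=0$ and
near $y=1$ for $n=1$. We use \eqref{symm} to define them on the other intervals $[n,n+1]$.
The relations near $0$ and $1$ show that the pieces fit together analytically, and
\eqref{link} allows us to define $\alpha_k$ by \eqref{dress}.
\end{proof}

We record some consequences. From \eqref{symm} we get $\xi_{k+2}(y+2)=\xi_k(y)$, and
likewise for $\theta_k$ and $\alpha_k$. We also get $\alpha_0(-y)=-\overline{\alpha_1(y)}$.
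Since $\re\alpha_1=\Phi_y$ on the segment, it follows that
\begin{equation}\label{period}
 \int_0^1\alpha_1\,dy-\int_{-1}^0\alpha_0\,dy=2\big(\xi_1(1)-\xi_0(0)\big).
\end{equation}
For $A\in\mL$ the identity $A\xi_k\cdot\xi_k=\kappa$ holds for $k=0,1$ by analytic
continuation from the boundary, and then for all $k$ by periodicity. By \eqref{dress},
\begin{equation}\label{products}
 A\xi_k\cdot\xi_k=\kappa,\qquad A\xi_k\cdot\alpha_k=-\kappa\theta_k,\qquad
 A\xi_k\cdot\alpha_{k+1}=\kappa\theta_k.
\end{equation}
Finally, Lemma \ref{nondeg} shows that $\theta_0+\theta_1\not\equiv0$ on $\R$, and that the
components of $\alpha_1(y)$ are linearly independent over $\C$.

\section{Quadrics containing the boundary}\label{section:quadrics}

In this section we use the chain to study $\mL$ and $\mP$. By a {\it solution} we mean a
sequence $F=(F_k)_{k\in\Z}$ of complex valued real analytic functions on $\R$ with
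\begin{equation}\label{solution}
 (F_{k+1}-F_k)'=\theta_k(F_{k+1}+F_k)\quad\mbox{for all }k.
\end{equation}
Its {\it support} is the set of $k$ with $F_k\not\equiv0$. The shift
$(TF)_k(y)=F_{k-2}(y-2)$ preserves solutions. Let $\F_i$ be the space of solutions with
$F_k=0$ for $k\leq i$, and let $\F=\bigcup_i\F_i$.

If $F\in\F_i$, then $F_{i+1}'=\theta_iF_{i+1}$, so $F_{i+1}$ is either identically zero or
nowhere zero. Conversely any such $F_{i+1}$ occurs, since we can solve \eqref{solution} for
the later terms in turn. Thus $\F_i/\F_{i+1}$ is one dimensional. Now $T$ maps $\F_i$ onto
$\F_{i+2}$, and a series $\sum_{n\geq n_0}a_nT^nF$ has only finitely many nonzero terms in
each component. It follows that $\F$ is a {\it two dimensional} vector space over the field
$\C((T))$ of formal Laurent series.

For $F\in\F$ we put $Y_k=\sum_{l<k}(F_{l+1}-F_l)\xi_l$. By \eqref{dress} and
\eqref{solution} the derivative of $(F_{k+1}-F_k)\xi_k$ is
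$F_{k+1}\alpha_{k+1}-F_k\alpha_k$. Therefore
\begin{equation}\label{Yk}
 Y_k'=F_k\alpha_k.
\end{equation}
Given $A\in\mL$ we set $c_{kl}=A\xi_k\cdot\xi_l-\kappa$, so that $c_{kl}=c_{lk}$ and
$c_{kk}=0$, and we put
\[ \mu_k=\sum_{l<k}c_{kl}(F_{l+1}-F_l)=A\xi_k\cdot Y_k-\kappa F_k
        =A\xi_k\cdot Y_{k+1}-\kappa F_{k+1}. \]
We define $K_AF$ to be the sequence $G$ which vanishes for very negative $k$ and satisfies
$G_{k+1}+G_k=2\mu_k$.

\begin{lemma}\label{operator}
The map $K_A$ is a $\C((T))$-linear endomorphism of $\F$, and $G=K_AF$ satisfies
\begin{equation}\label{Gk}
 G_k'=A\alpha_k\cdot Y_k-\kappa F_k'.
\end{equation}
\end{lemma}

\begin{proof}
Call the right side of \eqref{Gk} $\lambda_k$. Differentiating the last two expressions for
$\mu_k$ and using \eqref{dress}, \eqref{products} and \eqref{Yk}, we find
\[ \mu_k'=\lambda_k+\theta_k\mu_k=\lambda_{k+1}-\theta_k\mu_k. \]
Thus $\lambda_k+\lambda_{k+1}=2\mu_k'$, and \eqref{Gk} follows by induction on $k$. Also
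$\lambda_{k+1}-\lambda_k=2\theta_k\mu_k$, which is \eqref{solution} for $G$. The map $K_A$
commutes with $T$ by periodicity. It commutes with Laurent series in $T$ because $G_k$
depends only on the $F_l$ with $l\leq k$.
\end{proof}

The {\it level} of $A$ is the least $d\geq1$ such that $c_{i+d,i}\not\equiv0$ for some $i$.
If there is no such $d$ the level is infinite, and $K_A=0$. For $A$ of finite level $d$ we
call $i$ {\it active} if $c_{i+d,i}\not\equiv0$. By periodicity this depends only on the
parity of $i$.

\begin{lemma}\label{level}
If $A$ has finite level $d$, then $K_A\F_i\subset\F_{i+d}$. The induced map
$\F_i/\F_{i+1}\to\F_{i+d}/\F_{i+d+1}$ is nonzero if and only if $i$ is active, and in that
case $c_{i+d,i}$ has no zeros.
\end{lemma}

\begin{proof}
Let $F\in\F_i\setminus\F_{i+1}$ and $G=K_AF$. We have $\mu_k=0$ for $k<i+d$ and
$\mu_{i+d}=c_{i+d,i}F_{i+1}$. Hence $G\in\F_{i+d}$ and $G_{i+d+1}=2c_{i+d,i}F_{i+1}$. The
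function $F_{i+1}$ has no zeros, and $G_{i+d+1}$ is identically zero or has no zeros.
\end{proof}

\begin{lemma}\label{injective}
If $A\in\mP$, then $K_A$ is injective.
\end{lemma}

\begin{proof}
Let $w=\xi_1-\xi_0$. By \eqref{products} we have $Aw\cdot\alpha_1=-(\theta_0+\theta_1)$,
and then by \eqref{dress}
\[ w'=\theta_1w-(Aw\cdot\alpha_1)\xi_0. \]
So $Aw$ satisfies a homogeneous linear differential equation. It is not identically zero,
since $\theta_0+\theta_1\not\equiv0$, and therefore it vanishes nowhere.

By Lemma \ref{level} it suffices to show that $A$ has finite level and that both parities
are active. Since $A$ is real, \eqref{symm} gives $c_{0,-1}(-y)=\overline{c_{1,0}(y)}$.
This settles the case of level $1$. Otherwise $c_{k+1,k}\equiv0$ for all $k$. By
\eqref{symm} we have $\bar w=\xi_{-1}-\xi_0$ at $y=0$ and $\bar w=\xi_1-\xi_2$ at $y=1$, so
\[ c_{1,-1}(0)=(Aw\cdot\bar w)(0),\qquad c_{2,0}(1)=(Aw\cdot\bar w)(1). \]
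Both are positive, because $A$ is positive semidefinite and $Aw\neq0$. Thus the level is
$2$ and both parities are active.
\end{proof}

We now distinguish two cases, according to whether there are solutions of finite support.

\begin{proposition}\label{finite}
Assume there is a nonzero solution of finite support. Then there is a nonzero $v\in\C^m$
which is an eigenvector, with nonzero eigenvalue, of every $A\in\mP$.
\end{proposition}

\begin{proof}
Choose a nonzero solution $F$ supported in an interval $[a,b]$ of least possible length.
Since each $\F_i/\F_{i+1}$ is one dimensional, minimality implies that the solutions
supported in any given interval of this length form a space of dimension at most one. By
\eqref{Yk}, $Y_k$ is equal to a constant vector $v=v(F)$ for all $k>b$.

Let $A\in\mP$ and $G=K_AF$. We have $G_k=0$ for $k\leq a$. Define a sequence $P$ by
$P_k=G_k$ for $k\geq b$, together with the first of the relations
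\begin{equation}\label{tail}
 P_{k+1}+P_k=2Av\cdot\xi_k,\qquad P_k'=Av\cdot\alpha_k.
\end{equation}
This is consistent, since $\mu_k=Av\cdot\xi_k$ for $k\geq b$. The second relation holds for
$k>b$ by \eqref{Gk}, and then for all $k$ because $\alpha_k+\alpha_{k+1}=2\xi_k'$.

We claim that $TP=P$. The sequence $TP$ also satisfies \eqref{tail}, so $(TP-P)_k$ is a
fixed constant times $(-1)^k$. By \eqref{tail} and \eqref{period},
\begin{align*}
 P_2(1)-P_0(-1)&=2Av\cdot\big(\xi_1(1)-\xi_0(0)\big)
   -\big(P_1(1)-P_1(0)\big)+\big(P_0(0)-P_0(-1)\big)\\
 &=Av\cdot\Big(2\xi_1(1)-2\xi_0(0)-\int_0^1\alpha_1+\int_{-1}^0\alpha_0\Big)=0.
\end{align*}
The left side is $(P-TP)_2(1)$, so the claim follows.

It follows that $(1-T)K_AF$ is supported in $[a+1,b+1]$. It is nonzero by Lemma
\ref{injective}. Hence it is a nonzero multiple of $\tilde F=(1-T)K_IF$, and so
$K_AF=t_AK_IF$ with $t_A\neq0$. From \eqref{tail} we get $(Av-t_Av)\cdot\alpha_k=0$ for
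large $k$, and by periodicity for $k=1$. Therefore $Av=t_Av$.

It remains to arrange that $v\neq0$. The support of $\tilde F$ also has least length, so we
may use $\tilde F$ in place of $F$. Suppose that $v(F)=v(\tilde F)=0$. By \eqref{tail}, the
sequences $K_IF$ and $K_I\tilde F$ are then constant multiples of $(-1)^k$ for $k\geq b+1$,
and both vanish for $k\leq a$. Some nontrivial linear combination of them is supported in
$[a+1,b]$, and is zero by minimality. By Lemma \ref{injective}, $F$ and $\tilde F$ are
linearly dependent over $\C$. This is impossible, since $F_a\neq0$, $\tilde F_a=0$ and
$\tilde F\neq0$.
\end{proof}

\begin{proposition}\label{infinite}
Assume there is no nonzero solution of finite support. Then
$A(\xi_1(0)-\xi_0(0))\neq0$ for every nonzero $A\in\mL$.
\end{proposition}

\begin{proof}
{\em Step 1.} We compare the $K_A$ with Volterra operators.

If $F\in\F$ has $F_1=0$, then replacing $F_k$ by $0$ for $k>1$ gives a solution of finite
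support. This solution is zero, so $F\in\F_1$. Consequently the space
$\mathcal E=\{F_1:F\in\F\}$ is isomorphic to $\F/\F_1$ and is infinite dimensional over
$\C$.

For $A\in\mL$ define $U^A\in\mathcal V$ by
\[ U^A(y,s)=\int_s^yA\alpha_1(t)\cdot\alpha_1(s)\,dt. \]
If $U^A=0$ then $A=0$, since the components of $\alpha_1$ are independent. Fix $y_0\in\R$.
By \eqref{Yk} and \eqref{Gk}, for every $F\in\F$ the difference
\begin{equation}\label{compare}
 \big((K_A+\kappa)F\big)_1-U^A_{y_0}F_1
\end{equation}
lies in the span of the constants and the components of $\int_{y_0}^y\alpha_1$. In
particular, if $K_A=0$, then for each $y_0$ the operator $U^A_{y_0}-\kappa$ maps
$\mathcal E$ into a finite dimensional space. It is then not injective, and Lemma
\ref{volterra}(a) gives $A=0$. Thus every nonzero $A\in\mL$ has finite level.

\medskip\noindent
{\em Step 2.} For $A,B\in\mL$ the commutator $[K_A,K_B]$ is not invertible on $\F$.

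Put $X=K_A+\kappa(A)$ and $Z=K_B+\kappa(B)$, and put $U=U^A$ and $W=U^B$. Let $Q$ be a
polynomial in two noncommuting variables with no constant term. Applying \eqref{compare}
repeatedly, we see that for each $y_0$ the functions
\begin{equation}\label{words}
 \big(Q(X,Z)F\big)_1-Q(U,W)_{y_0}F_1,\qquad F\in\F,
\end{equation}
span a finite dimensional space. Just as in Step 1, it follows that $Q(X,Z)=0$ implies
$Q(U,W)=0$.

Now $X$ and $Z$ are $2\times2$ matrices over $\C((T))$. Their commutator has trace zero, so
its square is a scalar matrix and commutes with $X$ and $Z$. Hence $[U,W]^2$ commutes with
$U$ and $W$. If $[U,W]$ were nonzero, this would contradict Lemma \ref{volterra}(b).
Therefore $[U,W]=0$, and \eqref{words} shows that the functions $([X,Z]F)_1$ span a finite
dimensional space. Since $\mathcal E$ is infinite dimensional, $[X,Z]=[K_A,K_B]$ is not
surjective.

\medskip\noindent
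{\em Step 3.} We complete the proof.

Suppose that $A\neq0$ and $A\xi_1(0)=A\xi_0(0)$, so that $c_{0l}(0)=c_{1l}(0)$ for all $l$.
Let $d$ be the level of $A$. Taking $l=d$ gives $c_{d,0}(0)=c_{d,1}(0)=0$. By Lemma
\ref{level} the index $0$ is not active, so the active indices are exactly the odd ones.
Taking $l=1-d$ gives $c_{1,1-d}(0)=c_{0,1-d}(0)=0$. Thus $1-d$ is not active, and $d$ is
odd.

The conjugate matrix $\bar A$ also lies in $\mL$. By \eqref{symm}, the function $c_{-k,-l}$
for $\bar A$ takes at $-y$ the value $\overline{c_{kl}(y)}$. So $\bar A$ has level $d$, and
$i$ is active for $A$ if and only if $-i-d$ is active for $\bar A$. The active indices for
$\bar A$ are therefore exactly the even ones.

Consider the maps $\F_i/\F_{i+1}\to\F_{i+2d}/\F_{i+2d+1}$ induced by the two products. By
Lemma \ref{level}, the map induced by $K_AK_{\bar A}$ is nonzero exactly when $i$ is even,
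and the map induced by $K_{\bar A}K_A$ is nonzero exactly when $i$ is odd. Hence
$[K_A,K_{\bar A}]$ induces a nonzero map for every $i$, and so it is injective. Since $\F$
is finite dimensional over $\C((T))$, it is invertible. This contradicts Step 2.
\end{proof}

\section{The existence of maximizing metrics}\label{section:existence}

We now put these results together, beginning with the separation theorem.

\begin{proof}[Proof of Theorem \ref{separate}]
Suppose that every pair of points $p,q$ on different boundary components is identified by
some eigenmap. In the notation of Section \ref{section:reflection}, for each such pair
there is $A\in\mP$ with
\begin{equation}\label{allpairs}
 A\big(\Phi(p)-\Phi(q)\big)=0.
\end{equation}
Let $\Gamma_0$ and $\Gamma_1$ be lines lying over different components of $\p M$. We claim
that $\xi_{\Gamma_0}=\xi_{\Gamma_1}$. If not, the results of Section \ref{section:quadrics}
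apply to these lines, and there are two cases.

Assume first that there is a nonzero solution of finite support, and let $v$ be given by
Proposition \ref{finite}. Taking the dot product of \eqref{allpairs} with $v$, we find that
$v\cdot\Phi(p)=v\cdot\Phi(q)$ for all $p$ and $q$ on different components. Thus
$v\cdot\Phi$ is constant on $\p M$. Since $\sigma>0$ it must be zero, which contradicts the
independence of the components of $\Phi$.

Assume next that there is no such solution. For $z$ and $\zeta$ in the rectangle
$J\times[0,1]$ consider the linear map
\[ \mL\to\C^m,\qquad A\mapsto A\big(\xi_1(\zeta)-\xi_0(z)\big). \]
By \eqref{allpairs} it fails to be injective whenever $z$ is on the bottom side and $\zeta$
is on the top side. This failure means that all minors of size $\dim\mL$ vanish. The minors
are holomorphic in $z$ and in $\zeta$, so they vanish identically. Taking $z=\zeta=x_0$ we
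contradict Proposition \ref{infinite}. This proves the claim.

Since $\p M$ has at least two components, the claim implies that $\xi_\Gamma$ is the same
for all lines. By Proposition \ref{planar} we have $\mP=\{I\}$, and then \eqref{allpairs}
shows that $\Phi$ is constant on $\p M$. This contradicts \eqref{speed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{monotone}]
By Proposition \ref{strip} we need only find distinct points $p,q$, at which a strip can be
attached to give $M'$, such that no eigenmap for $\sigma_j(g)$ identifies them. If the
strip joins different boundary components, Theorem \ref{separate} provides such points.

Suppose that both ends lie on one component. We may assume that eigenmaps exist, and we
write them as $\vp=S\Phi$. The matrices $S^tS$ are bounded, because
$\int_{\p M}|S\Phi|^2\,ds=L(g)$ and the components of $\Phi$ are independent on $\p M$.
Hence $|\vp_{ss}|$ is bounded uniformly over all eigenmaps. By \eqref{speed}, any two
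distinct points which are sufficiently close together on the component will serve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on the first Betti number of $M$. For the disk the euclidean metric is
maximizing and $\sigma^*=2\pi$, by the theorem of R. Weinstock \cite{W}. Let $M$ be any
other surface, and assume that smooth maximizers exist on all surfaces of smaller first
Betti number. If $M_0\prec M$, we may apply Theorem \ref{monotone} to a maximizer at each
stage of the construction of $M$ from $M_0$. This gives $\sigma^*(M_0)<\sigma^*(M)$. In
particular $\sigma^*(M)>2\pi$.

Choose conformal classes $c_i$ with $\sigma^*(M,c_i)\to\sigma^*(M)$. By Theorem
\ref{known}(c) and Lemma \ref{topology}, after applying diffeomorphisms we may assume that
a subsequence converges to a class $c$. By Theorem \ref{known}(b) we have
$\sigma^*(M,c)=\sigma^*(M)>2\pi$, and Theorem \ref{known}(a) gives a smooth metric $g\in c$
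with $\sigma_1(g)L(g)=\sigma^*(M)$. By \cite[Proposition 5.2]{FS}, a smooth maximizing
metric on any surface with boundary has an eigenmap for $\sigma_1$. This is the required
branched free boundary minimal immersion, and \eqref{speed} gives the statement about the
induced metric.
\end{proof}

\end{document}
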